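\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\title{Optimal Anisotropic Voronoi Diagrams and Nets\\ on Curved Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the order of the second term in the asymptotics of optimal quantization, covering and packing on every closed Riemannian surface that is not flat. With $N$ sites, the relative loss against the planar honeycomb is $\Theta(N^{-1/2})$ for quantization and covering, and $\Theta(N^{-1/3})$ for packing. On the sphere, this gives the exact order of the error term in the Tammes problem. We also show that every optimal anisotropic Voronoi diagram has $\Theta(\sqrt N)$ cells that are not hexagonal.
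\end{abstract}

\section{Introduction}

An anisotropic Voronoi diagram divides a domain among a set of sites according to a Riemannian metric. Closeness is measured by geodesic distance, or by one of the cheaper substitutes of Labelle and Shewchuk~\cite{LS} and Du and Wang~\cite{DW}. Canas and Gortler~\cite{CG} proved that both substitutes give connected cells when the sites form a fine $\e$-net, that is, a set that is both a cover and a packing. Later work gave conditions for the dual to be a triangulation~\cite{CG2,BRW}. A main reason for studying nets is that they arise as solutions of problems in quantization and approximation~\cite{Gruber04,Clarkson}. The results above show that the diagrams of such solutions are well formed. They do not say what an optimal diagram looks like, or how good it is.

In two dimensions the answer is known to first order. The honeycomb is optimal in the plane for quantization, covering and packing~\cite{FT}. Gruber~\cite{Gruber01} showed that the same constants govern Riemannian surfaces, and that optimal sets of $N$ sites are nearly hexagonal around all but $o(N)$ of them. But a honeycomb does not fit on a curved surface, and to our knowledge the size of the resulting loss has not been determined, even on the round sphere. For the Tammes problem, which asks for the largest possible minimum distance $d_N$ among $N$ points of the unit sphere, the classical estimate of Habicht and van der Waerden~\cite{HW} (see~\cite{SK}) is
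\[ 0\le \big(8\pi/\sqrt3\big)^{1/2}N^{-1/2}-d_N\le CN^{-2/3}. \]
Fejes T\'oth's inequality~\cite{FT} improves the left side only to $cN^{-3/2}$. For approximation by circumscribed polyhedra, which is a quantization problem, Gruber~\cite{Gruber02} bounded the relative error by $O(N^{-1/4})$.

We find the exact order of the loss in all three problems. On a closed, non-flat surface of area $A$, the optimal quantization error, the size of a smallest $\e$-cover and the size of a largest $\e$-packing are, respectively,
\[
\frac{5A^2}{18\sqrt3\,N}+\Theta(N^{-3/2}),\qquad
\frac{2A}{3\sqrt3\,\e^2}+\Theta(\e^{-1}),\qquad
\frac{2A}{\sqrt3\,\e^2}-\Theta(\e^{-4/3}).
\]
Thus the two halves of the net condition respond to curvature with different exponents, and the gap in the Tammes problem is $\Theta(N^{-5/6})$. The first formula holds for the geodesic, Labelle/Shewchuk and Du/Wang distances alike. For each of them, an optimal diagram has $\Theta(\sqrt N)$ non-hexagonal cells in every open set on which the curvature does not vanish identically. Defects in such numbers, known as grain boundary scars, were predicted by Bowick, Nelson and Travesset~\cite{BNT} for crystals on a sphere, and have been seen in experiments~\cite{Bausch}.

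The proofs begin with stable forms of the planar inequalities, in the tradition of~\cite{Gruber01,GFT,BPT}. Our construction for covering and quantization joins patches of lattice along low-angle grain boundaries. That such boundaries are cheap is due to Read and Shockley~\cite{RS}; see~\cite{LL} for a rigorous treatment in a continuum model. We arrange the boundaries in a hierarchy whose total cost is a convergent series. The bounds on all configurations use the orientational and translational order parameters of two-dimensional crystals~\cite{NH}. We show that the first nearly solves the Cauchy--Riemann equation and that, for packings, the second nearly solves the Helmholtz equation. Each equation then detects the curvature.

\section{Preliminary definitions}

Let $(M,g)$ be a smooth, closed, connected Riemannian surface, with area $A$, Gaussian curvature $K$ and geodesic distance $d$. We write $\log_v$ for the local inverse of $\exp_v$.

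\begin{definition}
A \emph{cost} is a continuous function $D:M\times M\to[0,\infty)$ that is positive off the diagonal, is smooth near the diagonal, and satisfies $D(v,\exp_v y)=|y|^2+O(|y|^3)$.
\end{definition}

The basic example is $d^2$, and every cost lies between two positive multiples of it. If $M$ is a periodic planar domain with metric $Q$, the squared distances $(x-v)^tQ_v(x-v)$ of~\cite{LS} and $(x-v)^tQ_x(x-v)$ of~\cite{DW}, minimized over periodic copies, are costs. Quantization of a smooth positive density $p$ with respect to a metric $h$ is also included: take $g=p^{1/2}h$ and $D(v,x)=p(x)^{1/2}d_h(v,x)^2$.

Given a finite set $V$ of sites, the \emph{cell} of $v\in V$ is the set of $x$ with $D(v,x)\le D(w,x)$ for all $w\in V$. When $D=d^2$ we call it the \emph{geodesic cell}. Let
\[ E_N=\min_{|V|\le N}\int_M\min_{v\in V}D(v,x)\,dx, \]
and call a minimizer an \emph{optimal quantizer}. Let $N_c(\e)$ be the least size of a set $V$ with $d(x,V)\le\e$ for all $x$. Let $N_p(\e)$ be the greatest size of an \emph{$\e$-separated} set, one whose mutual distances are at least $\e$.

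\begin{definition}
A cell is \emph{hexagonal} if it is a closed topological disc, it meets exactly six other cells, and the six intersections are consecutive arcs that make up its boundary and overlap only at their endpoints. A site whose cell is not hexagonal is a \emph{defect}.
\end{definition}

\section{Setup}

Let $\Lambda\subset\R^2$ be the triangular lattice with unit edges. Its Voronoi hexagon has area, circumradius and mean squared distance to the center
\[ a_0=\sqrt3/2,\qquad \rho_0=1/\sqrt3,\qquad m_0=5/36. \]
We work on the enlarged surface $M_R=(M,R^2g)$, with $R$ large, and again write $d$ and $D$ for the rescaled distance and cost. Its area is $AR^2$ and its curvature is $K/R^2$. Constants $c,C>0$, and those implicit in $O$, $\Theta$ and $\lesssim$, never depend on $R$. A $\Theta$ term is always positive. A \emph{net} is a $c$-separated subset of $M_R$ with covering radius at most $C$.

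In normal coordinates on a ball of radius $t\le cR$, the metric is Euclidean up to $O(t^2/R^2)$ and the Christoffel symbols are $O(t/R^2)$. For bounded $y,y'$,
\begin{align}
d(\exp_vy,\exp_vy')^2&=|y-y'|^2+O(|y|^2|y'|^2/R^2),\label{eq:d}\\
D(v,\exp_vy)&=|y|^2+T_v(y)/R+O(R^{-2}),\label{eq:D}
\end{align}
where $T_v$ is a bounded cubic form. The error in~\eqref{eq:d} has this form because it vanishes, with its gradient, when $y=0$ or $y'=0$.

\begin{definition}
The \emph{strain} $s(v)$ of a site is the least $s\le1/100$ with the following property: exactly six other sites lie within distance $3/2$ of $v$, and their images under $\log_v$ are within $s$ of the six vertices of a regular hexagon of side $1$ centered at $0$. If there is no such $s$, then $s(v)=1$.
\end{definition}

We will use the following consequence of the law of cosines.
\begin{equation}\label{eq:hex}
\parbox{0.82\textwidth}{A point at distance between $0.9$ and $1.6$ from the center of a regular hexagon of side $1$ is within $0.89$ of one of its vertices.}
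\end{equation}

The next lemma bounds the total strain by the loss against the honeycomb. Strain enters quadratically for quantizers and covers, but linearly for packings, and this is the origin of the two exponents. The proof relies on Lemmas~\ref{lem:poly}--\ref{lem:net} of the Appendix.

\begin{lem}\label{lem:stab}
Let $V\subset M_R$.
\begin{enumerate}
\item[(a)] If $V$ is an optimal quantizer with $N=AR^2/a_0$ sites and error $\mathcal E$, then $c\sum_v s(v)^2\le \mathcal E-m_0AR^2+C$.
\item[(b)] If $V$ has covering radius at most $\rho_0$ and $|V|=O(R^2)$, then $c\sum_v s(v)^2\le a_0|V|-AR^2+C$.
\item[(c)] If $V$ is a maximal $1$-separated set, then $c\sum_v s(v)\le AR^2-a_0|V|+C$.
\end{enumerate}
\end{lem}
\begin{proof}
In each case the covering radius is bounded (by Lemma~\ref{lem:net} in case (a)). Lemma~\ref{lem:poly} gives polygons $P_v$ with $n_v$ sides such that $\sum(n_v-6)\le C$ and $\sum|P_v|=AR^2+O(1)$. Let $\delta_v=\delta(P_v)$ be the deviation defined before Lemma~\ref{lem:ineq}.

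We first show that $\sum s(v)^2\lesssim\sum\delta_v^2$. Fix a small $\eta$. If $\delta_v\le\eta$, no other site is within $0.95$ of $v$. Moreover, reflecting $0$ in the sides of $P_v$ gives six sites within $O(\delta_v)$ of the vertices of a regular hexagon of side $1$. If these six also have $\delta\le\eta$, then~\eqref{eq:hex} excludes further sites within $3/2$, and $s(v)\lesssim\delta_v$. Since sites with $\delta\le\eta$ are separated, the number of sites not covered by this argument is $O(\#\{v:\delta_v>\eta\})$. The claim follows.

(a) Here $V$ is a net. On the geodesic cell of $v$, the difference $D(v,x)-\min_wD(w,x)$ is $O(1/R)$. It vanishes unless $d(w,x)^2-d(v,x)^2=O(1/R)$ for another site $w$, which by~\eqref{eq:d} happens on a set of area $O(1/R)$. So by~\eqref{eq:D},
\[ \mathcal E=\sum_v\int_{P_v}\big(|y|^2+T_v(y)/R\big)\,dy+O(1). \]
As $T_v$ is odd, $\int_{P_v}T_v=O(\delta_v)$. Summing Lemma~\ref{lem:ineq}(i) gives
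\[ \mathcal E\ge m_0AR^2+\sum_v(c\delta_v^2-C\delta_v/R)-C\ge m_0AR^2+\frac c2\sum_v\delta_v^2-C'. \]

(b) Apply Lemma~\ref{lem:ineq}(ii) to $(1-CR^{-2})P_v$ and sum over $v$.

(c) The set $X=(1+CR^{-2})\log_v(V\cap B(v,3))$ is $1$-separated, and the cell of $0$ in $X$ lies in $(1+CR^{-2})P_v$. Lemma~\ref{lem:pack} and~\eqref{eq:hex} give $|P_v|\ge a_0+c\,s(v)-CR^{-2}$. Now sum over $v$.
\end{proof}

\begin{lem}\label{lem:hexcell}
There is $\eta_0>0$ such that, in a net, a site with $s(v)\le\eta_0$ has a hexagonal cell, bordered by the cells of its six nearest sites in their cyclic order. In particular, the number of defects is $O(\sum s(v)^2)$.
\end{lem}
\begin{proof}
Since $D$ is comparable to $d^2$, the cell of $v$ and all sites that compete for its points lie within bounded distance of $v$. There, in normal coordinates, $D(w,y)=|y-\log_vw|^2+O(1/R)$ in the $C^1$ norm. Without the error term, the cell is a nearly regular hexagon whose sides meet transversally, and all sites other than $v$ and its six neighbors are worse on it by a fixed margin. By the implicit function theorem this structure survives a $C^1$-small perturbation.
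\end{proof}

\section{Optimal diagrams and nets}

Section~\ref{sec:constr} builds a set of sites in $M_R$ whose loss is $O(R)$, both as a cover and as a quantizer. Section~\ref{sec:defects} shows that any net this good has at least $cR$ defects, which yields Theorems~\ref{th:quant} and~\ref{th:cover}. Section~\ref{sec:pack} shows that the loss for packings has order $R^{4/3}$ (Theorem~\ref{th:pack}).

\subsection{A hierarchical arrangement of sites}\label{sec:constr}

The sites will be the preimages of a point under a nearly isometric map to the torus $\R^2/\Lambda$. We define this map separately on small squares, or \emph{grains}, orienting the grains so that large mismatches of angle are rare. We then stitch neighboring grains together. The stitches distort the lattice, and a final compression makes up for this.

\begin{lem}\label{lem:constr}
For every large $R$ there is $V\subset M_R$ with $|V|\le AR^2/a_0+CR$ and
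\[ \max_x d(x,V)\le\rho_0+C/R,\qquad \int_{M_R} d(x,V)^2\,dx\le m_0AR^2+CR. \]
\end{lem}
\begin{proof}
Divide $M$ into finitely many pieces with piecewise smooth boundaries, each inside a small coordinate square whose coordinates preserve area. We treat one piece. After enlargement its square has side $\Theta(R)$, and the metric has determinant one, is comparable to the Euclidean metric, and has derivatives $O(1/R)$. Lengths and derivatives below refer to these coordinates, except for $d$. For a map $f$ to the plane or the torus, let $e(f)$ be the distance from $df_x$ to the orientation-preserving isometries $T_xM_R\to\R^2$. Our maps may jump across certain curves, called \emph{cuts}. The boundary of the piece is a cut.

\medskip\noindent\emph{Grains.}
Subdivide the square dyadically down to generation $m$, where $2^m=\Theta(R^{1/4})$. The squares of generation $m$ are the grains. Choose a positive orthonormal frame at the center of the whole square, and pass it from the center of each dyadic square to the centers of its children by parallel transport along segments.

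For a grain $G$, let $y$ be the normal coordinates given by its center and frame, and let $J(y)\,dy$ be the area element. Put
\[ f_G=\Big(\int_0^{y_1}J(t,y_2)\,dt,\ y_2\Big). \]
On the tripled grain we have $\det df_G=1$ and $|\nabla^2f_G|\lesssim1/R$, and $df_G$ is within $O(4^{-m})$ of the radially transported coframe. In particular $e(f_G)^2\lesssim 1/R$.

Say that the common side of two grains $G,G'$ has \emph{level} $j$ if their last common ancestor has generation $j$. The sides of level $j$ have total length $O(2^jR)$. Near such a side, the two coframes differ by the holonomy of a loop of length $O(2^{-j}R)$. The curvature is $O(R^{-2})$, so
\begin{equation}\label{eq:angle} |df_G-df_{G'}|\lesssim4^{-j}. \end{equation}

\medskip\noindent\emph{Stitching.}
Put $w_j=2^{4j/3}$, so that $w_j^3\lesssim R$. Let $j_0$ be a large constant, to be chosen later. The sides of level $j<j_0$ are cuts, and so are the parts of all sides within $10w_m$ of their ends.

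Consider the rest of a side of level $j\ge j_0$, and write $w=w_j$. Suppose that it lies on the line $x_2=0$, with $G$ below and $G'$ above. We choose points $p_0,p_1,\dots$, called \emph{tips}, with $|x_2|\le w$ and with first coordinates spaced $w$ apart. We start at the left end. Given $p_i$ and $b\in\Lambda$, consider on $B(p_i,10w)$ the displacement
\[ \zeta=f_G^{-1}\circ(f_{G'}-b)-\mathrm{id}. \]
There is a constant $C_1$ such that, by the choice of $b$, we can put $\zeta(p_i)$ within $C_1$ of $(10C_1,\pm3C_1)$. We take the sign that points toward the side (either sign if $p_i$ is on it). By~\eqref{eq:angle}, $|\nabla\zeta|\lesssim w^{-3/2}$. Also $|\nabla^2\zeta|\lesssim1/R\lesssim w^{-3}$, and $\det(I+\nabla\zeta)=1$ gives $|\dv\zeta|\lesssim w^{-3}$. Take the affine Taylor polynomial of $\zeta$ at $p_i$ and remove the trace of its linear part. This gives
\[ \zeta=\nabla^\perp\psi+\zeta_1,\qquad |\nabla^k\zeta_1|\lesssim w^{-1-k}\quad(k=0,1,2), \]
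where $\psi$ is quadratic and $\psi(p_i)=0$. For large $j_0$, the field $\nabla^\perp\psi$ stays within $2C_1$ of $(10C_1,\pm3C_1)$. Follow it from $p_i$ until $x_1$ has increased by $w$, and let $p_{i+1}$ be the point reached. Then $|x_2|\le w$ at $p_{i+1}$, and $\psi(p_{i+1})=0$. When less than $w$ of the side remains, that remainder becomes a cut, as does the vertical segment from the last tip to the side.

Between $p_i$ and $p_{i+1}$, let $t\in(0,w)$ be the first coordinate measured from $p_i$, and let $x_2=l(t)$ be the segment joining them. The \emph{lens} is the region $|x_2-l(t)|\le t(w-t)/w$. Fix a smooth $\chi_0$ equal to $0$ on $(-\infty,-\frac12]$ and to $1$ on $[\frac12,\infty)$, and put
\[ \chi=\chi_0\Big(\frac{x_2-l(t)}{t(w-t)/w}\Big),\qquad u=\nabla^\perp(\chi\psi)+\chi\zeta_1. \]
Let $\rho\le w$ be the distance to the nearer of the two tips. On the lens, $|\nabla^k\chi|\lesssim\rho^{-k}$. Also $|\psi|\lesssim\rho$, since $\psi$ vanishes at both tips. Therefore
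\[ |\nabla^ku|\lesssim\rho^{-k}\quad(k=0,1,2),\qquad |\dv u|\lesssim\rho^{-2}. \]
Define $f$, modulo $\Lambda$, as $f_G\circ(\mathrm{id}+u)$ on each lens, $f_G$ below the chain of lenses, and $f_{G'}$ above it. Elsewhere $f$ is the map of the grain. Since $u=0$ near the bottom of a lens and $u=\zeta$ near its top, $f$ is smooth away from cuts and tips.

For a tip $p$ of level $j$, write $w_p=w_j$ and $r_p=|x-p|$, and call the disc $r_p\le w_p^{1/10}$ its \emph{core}. Put
\[ \mu_p=r_p^{-2}\exp(-r_p/w_p),\qquad \mu=\sum_p\mu_p. \]
On a lens $\rho^{-2}\lesssim\mu$. So outside cuts and cores, with a constant independent of $j_0$,
\begin{equation}\label{eq:f} |\det df-1|+e(f)^2+|\nabla^2f|\lesssim\mu+1/R. \end{equation}

\medskip\noindent\emph{Compression.}
Let $X=\sum_pX_p$, where
\[ X_p(x)=-\frac{x-p}{r_p^2}\int_{r_p}^\infty\exp(-t/w_p)\,\frac{dt}t. \]
Then $\dv X_p=\mu_p$. Outside the core the integral is $O(\exp(-r_p/w_p)\log w_p)$, so
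\[ |X_p|\lesssim\mu_pr_p\log w_p,\quad |\nabla X_p|\lesssim\mu_p\log w_p,\quad |\nabla^2X_p|\lesssim\mu_pw_p^{-1/10}\log w_p. \]
The tips of level $j$ are $w_j$-separated. Summing over them, outside the cores, gives $\sum\mu_p\lesssim w_j^{-1/5}$ and $\sum\mu_pr_p\lesssim w_j^{-1/10}$. By Cauchy--Schwarz, $|\nabla X|^2\lesssim\mu\sum_p\mu_p\log^2w_p$. Summing over $j\ge j_0$, we obtain
\[ \mu+|X|+|\nabla X|\le\eta,\qquad |\nabla X|^2+|\nabla^2X|\le\eta\mu, \]
where $\eta\to0$ as $j_0\to\infty$. Note also that, outside the cores, $\mu$ changes by at most a factor of $2$ over any fixed distance once $j_0$ is large.

Let $F=f\circ(\mathrm{id}+BX)$, where $B$ is a large constant and $j_0$ is so large that $B^2\eta\le1/2$. Let $Z_t$ be the $t$-neighborhood of the cuts and cores. By~\eqref{eq:f}, outside $Z_{1/2}$ we have
\begin{equation}\label{eq:F}
\det dF=1+B\mu+O(\mu+1/R),\qquad e(F)^2+|\nabla^2F|\lesssim\mu+1/R,
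\end{equation}
with constants independent of $B$.

\medskip\noindent\emph{The sites.}
For $\tau\in\R^2/\Lambda$, let $V_\tau$ be the set of points of the piece, outside $Z_1$, at which $F=\tau$. Let $x$ be a point of the piece outside $Z_{C_2}$, with $C_2$ a large constant, and let $S=(dF_x)^{-1}:\R^2\to T_xM_R$. By~\eqref{eq:F} and the inverse function theorem,
\[ d(x,V_\tau)\le\min\{|Sz|:z\in\tau-F(x)\}+O(\mu+1/R), \]
where $\tau-F(x)$ is viewed as a coset of $\Lambda$. As $\tau$ varies, the maximum and the mean square of this minimum are the covering radius and the mean squared distance of the lattice $S\Lambda$. Both are smooth functions of $S^tS$ near $I$. Both are invariant under rotation by $\pi/3$, so their derivatives at $I$ vanish in traceless directions. They therefore equal $\rho_0(\det S)^{1/2}$ and $m_0\det S$, up to $O(e(F)^2)$. Fix $B$ so large that the term $B\mu$ in~\eqref{eq:F} outweighs all the terms $O(\mu)$, and then fix $j_0$. We get
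\begin{equation}\label{eq:good}
\max_\tau d(x,V_\tau)\le\rho_0+C/R,\qquad \operatorname*{mean}_\tau d(x,V_\tau)^2\le m_0+C/R.
\end{equation}

It remains to count. The cuts have total length $O(2^{j_0}R+4^mw_m)=O(R)$. There are $O(2^jR/w_j)$ tips of level $j$. Each has a core of area $O(w_j^{1/5})$, outside which $\mu_p$ has integral $O(\log w_j)$. Since
\[ \sum_j2^jR\,w_j^{-4/5}=R\sum_j2^{-j/15}=O(R), \]
each fixed neighborhood $Z_t$ has area $O(R)$, and $\mu$ has integral $O(R)$ outside the cores. By the area formula and~\eqref{eq:F}, the mean of $|V_\tau|$ is at most the area of the piece divided by $a_0$, plus $O(R)$.

The same bound holds for every $\tau$. Indeed, lifting a shortest path from $\tau$ to $\tau'$ injects $V_\tau\setminus Z_{C_2}$ into $V_{\tau'}$. Also $|V_\tau\cap Z_{C_2}|=O(R)$, because $F$ is injective on small balls of a fixed radius. Hence $|V_\tau|\le|V_{\tau'}|+O(R)$ for all $\tau,\tau'$.

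Choose $\tau$ for which the integral of $d(x,V_\tau)^2$ outside $Z_{C_2}$ is at most its mean. Add $O(R)$ sites that cover $Z_{C_2}$ with radius $\rho_0$, and take the union over the pieces. The lemma follows from~\eqref{eq:good}.
\end{proof}

\subsection{Optimal quantizers and covers}\label{sec:defects}

The direction of a triangular lattice is defined up to a sixth root of unity, so a nearly hexagonal set defines a sextic differential of nearly unit length. We show that, if defects are few, this differential is nearly holomorphic, which forces the metric to be flat.

We use the rigidity theorem of Friesecke, James and M\"uller~\cite[Theorem 3.1]{FJM}. There is a constant $C$ such that, for every planar disc $B$ and every $f\in W^{1,2}(B,\R^2)$, some $\Omega\in SO(2)$ satisfies $\int_B|df-\Omega|^2\le C\int_B\dist(df,SO(2))^2$.

\begin{lem}\label{lem:defects}
Let $U\subset M$ be an open set on which $K\not\equiv0$. For large $R$, a net in $M_R$ with $\sum s(v)^2=O(R)$ has at least $cR$ defects in $U$, where $c$ may depend on $U$.
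\end{lem}
\begin{proof}
Suppose that, along a sequence $R\to\infty$, the number of defects in $U$ is $n=o(R)$. Take an isothermal coordinate disc in $U$ on which $K\ne0$, and work in a slightly smaller disc. After enlargement the metric is $e^{2\nu}|dz|^2$, with $\nu(z)=\nu_0(z/R)$ and $\nu_0$ not harmonic. Let $\lambda\to\infty$ so slowly that $\lambda n=o(R)$ and $\lambda^2=o(R)$. Fix a Euclidean Delaunay triangulation of the sites in the $z$-plane. Since the sites form a net, the triangles that concern us have sides $\Theta(1)$ and angles bounded below.

Suppose that there is no defect in $B(z,4\lambda)$. Identify each cell that meets $B(z,3\lambda)$ with a regular hexagon, compatibly along common arcs. This gives $B(z,3\lambda)$ an atlas of orientation-preserving charts into the Voronoi tiling of $\Lambda$, whose transition maps are symmetries of that tiling. The disc is simply connected, so the charts continue to a developing map, unique up to such a symmetry. Send each site to the center of the image of its cell, and extend affinely over the Delaunay triangles. We obtain a map $f:B(z,2\lambda)\to\mathbb C$.

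Adjacent cells go to adjacent points of $\Lambda$, and sites at bounded distance are joined by a bounded chain of adjacent cells. So $|df|\lesssim1$. Together with Lemma~\ref{lem:hexcell}, this shows that on a triangle with vertex $v$,
\[ \dist(df,e^\nu SO(2))\lesssim s(v)+1/R. \]
By the rigidity theorem, the mean square distance on $B(z,\lambda)$ from $df$ to some fixed element of $e^{\nu(z)}SO(2)$ is $O(q(z))$, where
\[ q(z)=\lambda^{-2}\sum_{v\in B(z,2\lambda)}s(v)^2+\lambda^2/R^2,\qquad \int q=O(R). \]
Let $\alpha$ and $\beta$ be the convolutions of $\partial f$ and $\bar\partial f$ with a mollifier of radius $\lambda$. They are bounded, and
\[ \bar\partial\alpha=\partial\beta,\qquad \big||\alpha|-e^\nu\big|+|\beta|+\lambda|\nabla\alpha|\lesssim\sqrt q. \]
A different developing map multiplies $\alpha$ and $\beta$ by the same sixth root of unity. Thus $\alpha^6$ and $\alpha^5\beta$ are single-valued.

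Let $\chi$ be a cutoff with $|\nabla\chi|\le1/\lambda$ that equals $0$ within $5\lambda$ of the defects and $1$ beyond $6\lambda$. Put $\Psi=\chi\alpha^6$ and $S=6\chi\alpha^5\beta$. Then $\bar\partial\Psi=\partial S+h$, where
\[ h=\alpha^6\bar\partial\chi-6\alpha^5\beta\,\partial\chi-30\chi\alpha^4\beta\,\partial\alpha,\qquad
\int|h|\lesssim\lambda n+\lambda^{-1}\!\int q=o(R). \]
Now return to the original scale, which divides the integral of the error term by $R$. On a fixed disc we have $\bar\partial\Psi=\partial S+h$, with
\[ h\to0\ \text{in }L^1,\qquad S\to0\ \text{in }L^2,\qquad |\Psi|\to e^{6\nu_0}\ \text{in }L^1. \]
Extend $h$ and $S$ by zero. The Cauchy transform $\mathcal C$, which inverts $\bar\partial$, is bounded on $L^1$ of the disc, and the Beurling transform $\partial\mathcal C$ is bounded on $L^2$. So $\Psi-\mathcal Ch-\partial\mathcal CS$ is holomorphic in the disc, and differs from $\Psi$ by $o(1)$ in $L^1$. A subsequence converges locally uniformly to a holomorphic function $H$ with $|H|=e^{6\nu_0}$. Then $\nu_0$ is harmonic, a contradiction.
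\end{proof}

\begin{thm}\label{th:quant}
Suppose that $K\not\equiv0$, and let $D$ be any cost. As $N\to\infty$,
\[ E_N=\frac{5A^2}{18\sqrt3\,N}+\Theta(N^{-3/2}). \]
Moreover, if $U\subset M$ is open and $K\not\equiv0$ on $U$, then every optimal quantizer has $\Theta(\sqrt N)$ defects in $U$.
\end{thm}
\begin{proof}
Let $AR^2=a_0N$. Apply Lemma~\ref{lem:constr} at the scale $R-C'$, with $C'$ so large that at most $N$ sites are used. With~\eqref{eq:D} this gives
\[ E_N\le m_0AR^{-2}+O(R^{-3}), \]
and $m_0AR^{-2}$ is the stated main term. An optimal quantizer is a net in $M_R$ by Lemma~\ref{lem:net}, and its error there is $R^4E_N$. Lemma~\ref{lem:stab}(a) gives $\sum s(v)^2=O(R)$. If $n$ is the number of defects in $U$, then Lemmas~\ref{lem:defects}, \ref{lem:hexcell} and~\ref{lem:stab}(a) give
\[ R\lesssim n\lesssim\sum s(v)^2\lesssim R^4E_N-m_0AR^2+C\lesssim R. \]
This proves both claims.
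\end{proof}

\begin{thm}\label{th:cover}
If $K\not\equiv0$, then as $\e\to0$,
\[ N_c(\e)=\frac{2A}{3\sqrt3\,\e^2}+\Theta(\e^{-1}). \]
\end{thm}
\begin{proof}
Let $R=\rho_0/\e$. Lemma~\ref{lem:constr}, at the scale $R+C'$, gives $N_c(\e)\le AR^2/a_0+O(R)$. By Lemma~\ref{lem:stab}(b), a smallest cover $V\subset M_R$ has $\sum s(v)^2=O(R)$.

Let $V'$ be a maximal $\frac12$-separated subset of $V$. It is a net. Every deleted site had strain $1$, and its deletion affects the strain of boundedly many sites of $V'$. So the sum of squared strains grows by at most a constant factor. By Lemmas~\ref{lem:defects} and~\ref{lem:hexcell}, this sum is at least $cR$ for $V'$, and hence at least $c'R$ for $V$. Lemma~\ref{lem:stab}(b) now gives $a_0N_c(\e)-AR^2\gtrsim R$.
\end{proof}

\subsection{Optimal packings}\label{sec:pack}

The relevant length for packings is $L=R^{2/3}$. At this scale, curvature changes the sides of a triangle by about one lattice spacing. We show that a packing with loss $o(R^{4/3})$ would carry waves that keep their phase along geodesics of length $L$. Comparing phases around a triangle then gives a contradiction.

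Assume, until the end of Lemma~\ref{lem:transport}, that $M$ is oriented and that, along a sequence $R\to\infty$, we have maximal $1$-separated sets $V\subset M_R$ with
\begin{equation}\label{eq:assume} \sum_v s(v)=o(R^{4/3}). \end{equation}
Put $\sigma(x)=R^{-2}+\sum_{v\in B(x,10)}s(v)$. Its mean over $M_R$ is $\bar\sigma=o(1/L)$. We can therefore choose a radius $r\le L^{2/3}$ with
\[ r^2/L\to\infty,\qquad r^2\bar\sigma\to0. \]

A \emph{lattice} in a tangent plane will mean a congruent copy of $\Lambda$, not necessarily through $0$. The distance between lattices $\Gamma,\Gamma'$ is the least $|\theta|+|b|$ with $\Gamma'=e^{i\theta}\Gamma+b$. To \emph{roll} a lattice from $x$ to $x'$, translate it by $-\log_xx'$ and transport it in parallel along the geodesic. Rolling over a length $t$ multiplies distances between lattices by at most $1+t$.

For a site $v$, let $\Gamma_v$ be the lattice generated by the hexagon in the definition of $s(v)$, or any lattice if $s(v)=1$. For other points $x$, let $\Gamma_x$ be the lattice of a nearest site, rolled to $x$.

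The reciprocal lattice $\Gamma^*$ consists of the $\xi$ for which $e^{-i\xi\cdot p}$ takes the same value at all $p\in\Gamma$. Call this value $\theta_\Gamma(\xi)$, and note that $\theta_\Gamma$ is a character of $\Gamma^*$. There are six vectors of $\Gamma^*$ of length $k_1=4\pi/\sqrt3$, and six of length $k_2=\sqrt3k_1$, whose directions are turned by $\pi/6$. For $k\in\{k_1,k_2\}$ put
\[ w_{k,\Gamma}(y)=\sum_{\xi\in\Gamma^*,\,|\xi|=k}\theta_\Gamma(\xi)\,e^{i\xi\cdot y}. \]

\begin{lem}\label{lem:wave}
For $k\in\{k_1,k_2\}$ there is a function $W_k$ on $M_R$, bounded in $C^2$, with $|(\Delta+k^2)W_k|\lesssim\sigma$. For every unit vector $\omega$ at $x$ and $0\le t\le r$, it satisfies
\[ |W_k(\exp_xt\omega)-w_{k,\Gamma_x}(t\omega)|\lesssim r\sum_{i=0}^{\lfloor r\rfloor}\sigma(\exp_xi\omega). \]
\end{lem}
\begin{proof}
We claim that the lattice of any site in $B(x,4)$, rolled to $x$, is within $O(\sigma(x))$ of $\Gamma_x$. Distances between lattices are bounded, so we may assume that $\sigma(x)$ is small. A lattice is determined by two adjacent points. Hence the lattices of sites $v,v'\in B(x,10)$ at distance at most $3/2$ agree, after rolling, up to $O(s(v)+s(v'))$. Any site in $B(x,4)$ is joined to the site nearest to $x$ by boundedly many such steps: always move to the neighbor closest to the target. On bounded sets, rolling agrees with the change of normal coordinates up to $O(R^{-2})$ in $C^2$. This proves the claim.

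Take a partition of unity $\chi_v$ subordinate to the balls $B(v,2)$ and bounded in $C^2$, and put $W_k=\sum_v\chi_v\cdot(w_{k,\Gamma_v}\circ\log_v)$. By the claim, $W_k$ is within $O(\sigma(x))$ of $w_{k,\Gamma_x}\circ\log_x$ in $C^2(B(x,1))$. Since $w_{k,\Gamma}$ solves the Euclidean Helmholtz equation, the first estimate follows.

For the second, roll $\Gamma_x$ along the geodesic in unit steps. By the claim, step $i$ introduces an error $O(\sigma(\exp_xi\omega))$, and the remaining steps magnify it by $O(r)$.
\end{proof}

Fix a smooth radial $\varphi\ge0$ with integral $1$ and support in the unit disc, and let $\varphi_r(y)=r^{-2}\varphi(y/r)$. On the unit tangent bundle define
\[ a_k(x,\omega)=\int_{T_xM_R}W_k(\exp_xy)\,e^{-ik\omega\cdot y}\varphi_r(y)\,dy. \]
The bundle carries the measure $dx\,d\omega$, which is preserved by rotations of the fibers and by the geodesic flow $\Phi_t$.

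\begin{lem}\label{lem:transport}
Let $k\in\{k_1,k_2\}$ and $a=a_k$.
\begin{enumerate}
\item[(a)] For every $x$, the set of $\omega$ with $|a(x,\omega)|\ge1/4$ has measure $O(1/r)$.
\item[(b)] If $d(x,x')=O(1)$ and $\omega'$ is within $o(1/r)$ of the parallel transport of $\omega$, then $a(x',\omega')=e^{ik\omega\cdot\log_xx'}a(x,\omega)+o(1)$.
\item[(c)] If $T=O(L)$ and $0<\tau<1/4$, the set on which $|a|\ge3/4$ and $|a\circ\Phi_T-e^{ikT}a|>\tau$ has measure at most $\tau^{-1}o(R^2/r)$, where the $o$ term does not depend on $\tau$.
\end{enumerate}
\end{lem}
\begin{proof}
Write $W=W_k\circ\exp_x$.

(a) If $f$ is supported in a disc of radius $r$, then $\int_{|\xi|=k}|\hat f|^2\lesssim r\|f\|_2^2$. To see this on an arc that is a graph of bounded slope over the $\xi_1$ axis, use Cauchy--Schwarz in $y_2$ and Plancherel's theorem in $y_1$. Taking $f=W\varphi_r$ gives $\int|a|^2d\omega\lesssim1/r$.

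(b) Let $\nabla_e$ be the derivative obtained by moving $x$ in a unit direction $e$, with $\omega$ and $y$ parallel. The velocity of $\exp_xy$ is then given by a Jacobi field, and differs from $d(\exp_x)_ye$ by $O(r^2/R^2)$. Integration by parts gives
\begin{equation}\label{eq:der}
\nabla_ea-ik(\omega\cdot e)a=-\int We^{-ik\omega\cdot y}\,\partial_e\varphi_r\,dy+O(r^2/R^2).
\end{equation}
The right side is $o(1)$, and the derivative of $a$ in $\omega$ is $O(r)$. This proves (b).

(c) For $e=\omega$ we can do better. With $\Delta_0$ the Euclidean Laplacian,
\[ \int\big[(\Delta_0+k^2)W\big]e^{-ik\omega\cdot y}\varphi_r=\int We^{-ik\omega\cdot y}\big(\Delta_0\varphi_r-2ik\,\partial_\omega\varphi_r\big). \]
Combining this with Lemma~\ref{lem:wave} and~\eqref{eq:der}, we find
\[ |\nabla_\omega a-ika|\lesssim q(x):=r^{-2}+r^2/R^2+r^{-2}\int_{B(x,r)}\sigma. \]
Since $R^2=L^3$, the mean of $q$ is $o(1/L)$. Let $b=a\,\chi(|a|)$, where $\chi$ is smooth, takes values in $[0,1]$, and equals $0$ below $1/4$ and $1$ above $1/2$. The map $a\mapsto b$ is Lipschitz and commutes with multiplication by unit complex numbers. Hence $|\nabla_\omega b-ikb|\lesssim q(x)$, and the left side vanishes where $|a|<1/4$. By (a), its integral over the bundle is $o(R^2/(rL))$. Integrating along the flow gives
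\[ \|b\circ\Phi_T-e^{ikT}b\|_{L^1}=o(R^2/r). \]
Finally, $b=a$ wherever $|a|\ge1/2$ or $|b|\ge1/2$. Markov's inequality gives (c).
\end{proof}

\begin{thm}\label{th:pack}
If $K\not\equiv0$, then as $\e\to0$,
\[ N_p(\e)=\frac{2A}{\sqrt3\,\e^2}-\Theta(\e^{-4/3}). \]
\end{thm}
\begin{proof}
Let $R=1/\e$. A simple patchwork gives a good packing. Cut the pieces used in Lemma~\ref{lem:constr} by a coordinate grid of side $L$. In normal coordinates on each part, place the lattice $(1+CL^2/R^2)\Lambda$, and discard the points within distance $1$ of the boundary of the part. The result is $1$-separated, and its size is at least
\[ AR^2/a_0-O(L^2)-O(R^2/L)=AR^2/a_0-O(R^{4/3}). \]

If the matching upper bound on $N_p$ fails, Lemma~\ref{lem:stab}(c) gives a sequence satisfying~\eqref{eq:assume}. Passing to a double cover, we may assume that $M$ is oriented.

\medskip\noindent\emph{Perfect points.}
Let $\tau\to0$ slowly. Call $x$ \emph{perfect} if, for both values of $k$,
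\[ \int|W_k(\exp_xy)-w_{k,\Gamma_x}(y)|\,\varphi_r(y)\,dy\le\tau. \]
By Lemma~\ref{lem:wave} and the invariance of $dx\,d\omega$, the mean of this integral over $x$ is $O(r^2\bar\sigma)=o(1)$. So if $\tau$ decreases slowly enough, the imperfect points have area $O(\tau^2R^2)$, and the sets in Lemma~\ref{lem:transport}(c) have measure $O(\tau^2R^2/r)$. At a perfect point,
\[ a_k(x,\omega)=\sum_{\xi\in\Gamma_x^*,\,|\xi|=k}\theta_{\Gamma_x}(\xi)\,\hat\varphi\big(r(k\omega-\xi)\big)+O(\tau). \]
Here $\hat\varphi(0)=1$, $|\hat\varphi|<1$ elsewhere, and $\hat\varphi$ vanishes at infinity. Therefore:
\begin{equation}\label{eq:bragg}
\parbox{0.82\textwidth}{At a perfect point, $|a_k(x,\omega)|=1+o(1)$ if and only if $k\omega$ is within $o(1/r)$ of some $\xi\in\Gamma_x^*$. In that case $a_k(x,\omega)=\theta_{\Gamma_x}(\xi)+o(1)$.}
\end{equation}

\medskip\noindent\emph{A triangle and its three spokes.}
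Let $K_0=\max|K|$ and $t=K_0^{-1/3}L$. Given a unit tangent vector $\varpi=(x,\omega)$, define for $j\in\mathbb Z/3$:
\begin{itemize}
\item $\varpi_j$, the rotation of $\varpi$ by $2\pi j/3$;
\item $\varpi_j'=\Phi_t\varpi_j$, with base point $x_j$;
\item $\alpha_j$ and $\beta_j$, the rotations of $\varpi_j'$ by $5\pi/6$ and by $\pi/6$.
\end{itemize}
In the plane, the $x_j$ would form an equilateral triangle of side $\sqrt3\,t$, and $\Phi_{\sqrt3t}\alpha_j$ would equal $\beta_{j+1}$. Each of these vectors depends on $\varpi$ by a measure-preserving map.

Consider the $\varpi$ for which $x$ is perfect, $|K(x)|\ge K_0/2$, and $k_2\omega$ is within $\tau/r$ of $\Gamma_x^*$. They have measure at least $c\tau R^2/r$. Discard those for which, for some $j$, one of the following happens:
\begin{itemize}
\item $\varpi_j$ is in the set of Lemma~\ref{lem:transport}(c) for $k=k_2$, $T=t$;
\item $\alpha_j$ is in that set for $k=k_1$, $T=\sqrt3\,t$;
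\item $x_j$ is imperfect and $|a_{k_2}(\varpi_j')|\ge1/4$.
\end{itemize}
By Lemma~\ref{lem:transport}(a) and (c), we discard measure $O(\tau^2R^2/r)$, so some $\varpi$ remains. Fix it, and write $\approx$ for equality up to $o(1)$.

The three vectors of $\Gamma_x^*$ near the $k_2\varpi_j$ add up to zero. By~\eqref{eq:bragg}, $|a_{k_2}(\varpi_j)|\approx1$ and $\prod_ja_{k_2}(\varpi_j)\approx1$. Transport along the spokes gives $|a_{k_2}(\varpi'_j)|\approx1$ and
\begin{equation}\label{eq:spokes} \prod_ja_{k_2}(\varpi_j')\approx e^{3ik_2t}. \end{equation}
In particular each $x_j$ is perfect, and $k_2\varpi_j'$ is within $o(1/r)$ of some $\xi\in\Gamma_{x_j}^*$. Then $k_1\beta_j$ and $k_1\alpha_j$ are within $o(1/r)$ of two vectors of $\Gamma_{x_j}^*$ whose difference is $\xi$. By~\eqref{eq:bragg}, $|a_{k_1}(\alpha_j)|\approx1$ and
\begin{equation}\label{eq:corner} a_{k_1}(\beta_j)\approx a_{k_1}(\alpha_j)\,a_{k_2}(\varpi_j'). \end{equation}

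In normal coordinates at $x$, we see that $\Phi_{\sqrt3t}\alpha_j$ differs from $\beta_{j+1}$ by $O(t^3/R^2)=O(1)$ in position, and by $O(t^2/R^2)=o(1/r)$ in direction. Let $\ell_j=d(x_j,x_{j+1})$. By the first variation of distance, the component along the geodesic of the displacement from its end to $x_{j+1}$ is $\ell_j-\sqrt3\,t+O(1/t)$. Transport along this geodesic, followed by Lemma~\ref{lem:transport}(b), gives
\begin{equation}\label{eq:sides} a_{k_1}(\beta_{j+1})\approx e^{ik_1\ell_j}a_{k_1}(\alpha_j). \end{equation}
Multiply~\eqref{eq:corner} over $j$, do the same with~\eqref{eq:sides}, and compare with~\eqref{eq:spokes}. Since $k_2=\sqrt3k_1$,
\begin{equation}\label{eq:phase} \exp\Big(ik_1\sum_j(\ell_j-\sqrt3\,t)\Big)\approx1. \end{equation}

On the other hand, for $|y|,|y'|\le t$ we have the standard expansion
\[ d(\exp_xy,\exp_xy')^2=|y-y'|^2-\frac{K(x)}{3R^2}|y\wedge y'|^2+O(t^5/R^3). \]
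It gives $\ell_j\approx\sqrt3\,t-K(x)t^3/(8\sqrt3R^2)$, and so
\[ k_1\sum_j(\ell_j-\sqrt3\,t)\approx-\frac\pi2\,\frac{K(x)}{K_0}. \]
The right side has absolute value between $\pi/4$ and $\pi/2$, which contradicts~\eqref{eq:phase}.
\end{proof}

\subsection{The sphere}

\begin{cor}
For $N$ points on the unit sphere, the largest minimum distance and the least covering radius are
\[ \Big(\frac{8\pi}{\sqrt3\,N}\Big)^{1/2}-\Theta(N^{-5/6})\qquad\text{and}\qquad\Big(\frac{8\pi}{3\sqrt3\,N}\Big)^{1/2}+\Theta(N^{-1}). \]
The least value of $(\mathrm{area})^3/(\mathrm{volume})^2$ over convex polyhedra with $N$ faces is
\[ 36\pi+20\sqrt3\,\pi^2/N+\Theta(N^{-3/2}). \]
Every minimizer has $\Theta(\sqrt N)$ faces that are not hexagons with trivalent vertices.
\end{cor}
\begin{proof}
The first two formulas follow by inverting Theorems~\ref{th:pack} and~\ref{th:cover}. By Lindel\"of's theorem (see~\cite{FT}), a minimizing polyhedron is circumscribed about a ball, which we take to be the unit ball. If $V$ is the set of points of tangency, the faces project radially to the cells of $V$, and the quotient equals $9\int\sec^3d(x,V)\,dx$. Apply Theorem~\ref{th:quant} to the cost $D=\frac23(\sec^3\min(d,1)-1)$. The truncation does not affect the minimizers for large $N$, by Lemma~\ref{lem:net}.
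\end{proof}

Goldberg~\cite{Goldberg} conjectured that the minimizers are medial polyhedra. For large $N$ these are trivalent, with twelve pentagons and all other faces hexagons. The corollary shows that this fails for every large $N$.

\section{Conclusion}

On a curved surface, optimal quantizers and covers lose the equivalent of $\Theta(\sqrt N)$ sites against the honeycomb, while optimal packings lose $\Theta(N^{2/3})$. The first loss comes from keeping track of the direction of the lattice, and the second from also keeping track of its position. For quantization, neither the order of the loss nor the order of the number of defects depends on whether the diagram uses geodesic distance or the approximations of~\cite{LS,DW}.

The proofs give orders of magnitude only. We do not know whether the normalized second terms converge. For packings, the scale $L$ suggests a coefficient built from integrals of $|K|^{1/3}$. We also do not know whether the defects of an optimal diagram follow a hierarchy like that of Section~\ref{sec:constr}.

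\begin{thebibliography}{99}
\small
\bibitem{Bausch} A.~R. Bausch et al. Grain boundary scars and spherical crystallography. \emph{Science} 299 (2003).
\bibitem{BRW} J.-D. Boissonnat, M.~Rouxel-Labb\'e and M.~Wintraecken. Anisotropic triangulations via discrete Riemannian Voronoi diagrams. arXiv:1703.06487.
\bibitem{BPT} D.~P. Bourne, M.~A. Peletier and F.~Theil. Optimality of the triangular lattice for a particle system with Wasserstein interaction. \emph{Comm. Math. Phys.} 329 (2014).
\bibitem{BNT} M.~J. Bowick, D.~R. Nelson and A.~Travesset. Interacting topological defects on frozen topographies. \emph{Phys. Rev. B} 62 (2000).
\bibitem{CG} G.~D. Canas and S.~J. Gortler. Orphan-free anisotropic Voronoi diagrams. arXiv:1102.3670.
\bibitem{CG2} G.~D. Canas and S.~J. Gortler. Duals of orphan-free anisotropic Voronoi diagrams are triangulations. arXiv:1102.3673.
\bibitem{Clarkson} K.~L. Clarkson. Building triangulations using $\e$-nets. \emph{Proc. STOC}, 2006.
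\bibitem{DW} Q.~Du and D.~Wang. Anisotropic centroidal Voronoi tessellations and their applications. \emph{SIAM J. Sci. Comput.} 26 (2005).
\bibitem{GFT} G.~Fejes T\'oth. A stability criterion to the moment theorem. \emph{Studia Sci. Math. Hungar.} 38 (2001).
\bibitem{FT} L.~Fejes T\'oth. \emph{Lagerungen in der Ebene, auf der Kugel und im Raum}. Springer, 1953.
\bibitem{FJM} G.~Friesecke, R.~D. James and S.~M\"uller. A theorem on geometric rigidity and the derivation of nonlinear plate theory from three-dimensional elasticity. \emph{Comm. Pure Appl. Math.} 55 (2002).
\bibitem{Goldberg} M.~Goldberg. The isoperimetric problem for polyhedra. \emph{T\^ohoku Math. J.} 40 (1935).
\bibitem{Gruber01} P.~M. Gruber. Optimal configurations of finite sets in Riemannian 2-manifolds. \emph{Geom. Dedicata} 84 (2001).
\bibitem{Gruber02} P.~M. Gruber. Error of asymptotic formulae for volume approximation of convex bodies in $\mathbb E^3$. \emph{Proc. Steklov Inst. Math.} 239 (2002).
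\bibitem{Gruber04} P.~M. Gruber. Optimum quantization and its applications. \emph{Adv. Math.} 186 (2004).
\bibitem{HW} W.~Habicht and B.~L. van der Waerden. Lagerung von Punkten auf der Kugel. \emph{Math. Ann.} 123 (1951).
\bibitem{LS} F.~Labelle and J.~R. Shewchuk. Anisotropic Voronoi diagrams and guaranteed-quality anisotropic mesh generation. \emph{Proc. SoCG}, 2003.
\bibitem{LL} G.~Lauteri and S.~Luckhaus. An energy estimate for dislocation configurations and the emergence of Cosserat-type structures in metal plasticity. arXiv preprint, 2016.
\bibitem{NH} D.~R. Nelson and B.~I. Halperin. Dislocation-mediated melting in two dimensions. \emph{Phys. Rev. B} 19 (1979).
\bibitem{RS} W.~T. Read and W.~Shockley. Dislocation models of crystal grain boundaries. \emph{Phys. Rev.} 78 (1950).
\bibitem{SK} E.~B. Saff and A.~B.~J. Kuijlaars. Distributing many points on a sphere. \emph{Math. Intelligencer} 19 (1997).
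\end{thebibliography}

\section*{Appendix}

The lemmas below adapt classical arguments of Fejes T\'oth~\cite{FT} and Gruber~\cite{Gruber01,Gruber04} to the precision needed in Lemma~\ref{lem:stab}.

\begin{lem}\label{lem:poly}
Let $V\subset M_R$ have bounded covering radius, and let $C_v$ be the geodesic cell of $v$. There are convex polygons $P_v\subset T_vM_R$ with $n_v$ sides, each side lying on the Euclidean bisector of $0$ and $\log_vw$ for a site $w$ whose geodesic cell meets $C_v$, such that
\[ (1-CR^{-2})P_v\subset\log_vC_v\subset(1+CR^{-2})P_v,\qquad \sum_v(n_v-6)\le C. \]
\end{lem}
\begin{proof}
Suppose first that no point has four nearest sites. Call two sites adjacent if their geodesic cells meet. Define $P_v$ by the inequalities $2y\cdot q\le|q|^2$, where $q=\log_vw$ and $w$ is adjacent to $v$. By~\eqref{eq:d}, for bounded $y$,
\[ d(\exp_vy,w)^2-|y|^2=(1+O(R^{-2}))|q|^2-2y\cdot q. \]
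This gives the second inclusion. The set $\log_vC_v$ is star-shaped about $0$, and at its last point on any ray the left side vanishes for some adjacent $w$. This gives the first inclusion.

For each adjacent pair choose a common point of the two cells, and join it by geodesics to its two or three nearest sites. Interior points of these geodesics have a unique nearest site, so they form an embedded graph. Suppress the chosen points of degree two, and replace those of degree three by triangles. This embeds the adjacency graph in $M$. By Euler's formula it has at most $3|V|+C$ edges, so $\sum n_v\le6|V|+2C$.

Quadruples on a small geodesic circle form a seven-parameter family in $M^4$, so a general $V$ is a limit of sets of the kind just treated. Pass to a subsequence with a fixed adjacency graph, and use that graph to define $P_v$. The first inclusion passes to the limit, and the second follows as before.
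\end{proof}

Let $P$ be a convex polygon with $n$ sides and with $0$ in its interior. If $n\ne6$, put $\delta(P)=1$. If $n=6$, let $\delta(P)$ be the least $\delta$, truncated at $1$, such that the vertices of $P$ are, in order, within $\delta$ of those of a regular hexagon of circumradius $\rho_0$ centered at $0$.

\begin{lem}\label{lem:ineq}
There are absolute constants $\kappa,\kappa',c>0$ such that:
\begin{enumerate}
\item[(i)] $\int_P|y|^2dy\ge m_0(2|P|-a_0)-\kappa(n-6)+c\,\delta(P)^2$;
\item[(ii)] if $P\subset B(0,\rho_0)$, then $|P|\le a_0+\kappa'(n-6)-c\,\delta(P)^2$.
\end{enumerate}
\end{lem}
\begin{proof}
Split $P$ into $n$ triangles with apex $0$, apex angles $\phi_i$, legs $r_i,r_{i+1}$ and areas $A_i$. Let $G(\phi)$ be either $\sin\phi$ or $3\sin\phi/(2+\cos\phi)$. In both cases $G(0)=0$ and $G''<0$ on $(0,\pi)$; in the second, $G''=6\sin\phi\,(\cos\phi-1)/(2+\cos\phi)^3$. Comparing $G$ with its tangent at $\pi/3$, and using $\sum\phi_i=2\pi$, we get
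\begin{equation}\label{eq:conc}
\sum_iG(\phi_i)\le6G(\tfrac\pi3)+\kappa_G(n-6)-c\sum_i(\phi_i-\tfrac\pi3)^2,
\end{equation}
where $\kappa_G=G(\frac\pi3)-\frac\pi3G'(\frac\pi3)>0$. If $n\ne6$, the last sum is at least $(\pi/3)^2(n-6)^2/n\ge c$.

For (i), take the second choice of $G$. The moment of the $i$th triangle is $\frac16A_i(r_i^2+r_{i+1}^2+r_ir_{i+1}\cos\phi_i)$, which equals
\[ 2m_0A_i-m_0^2G(\phi_i)+\frac{(A_i-m_0G(\phi_i))^2}{G(\phi_i)}+\frac{A_i}6(r_i-r_{i+1})^2. \]
Sum over $i$, and use~\eqref{eq:conc} and $6m_0G(\frac\pi3)=a_0$. This gives (i) with a sum of squares in place of $c\,\delta(P)^2$. If that sum is a small number $\epsilon^2$, then $n=6$, $\phi_i=\pi/3+O(\epsilon)$, $A_i=a_0/6+O(\epsilon)$ and $r_i-r_{i+1}=O(\epsilon)$. Hence $\delta(P)=O(\epsilon)$.

For (ii), write $2A_i=\rho_0^2\sin\phi_i-(\rho_0^2-r_ir_{i+1})\sin\phi_i$ and use~\eqref{eq:conc} with $G=\sin$. If the nonnegative remainder is a small number $\epsilon^2$, then $n=6$, $\phi_i=\pi/3+O(\epsilon)$ and $r_i=\rho_0-O(\epsilon^2)$. Again $\delta(P)=O(\epsilon)$.
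\end{proof}

\begin{lem}\label{lem:pack}
In a $1$-separated subset of the Euclidean plane, the cell of a site with strain $s$ has area at least $a_0+cs$.
\end{lem}
\begin{proof}
It is classical~\cite{FT} that the area is at least $a_0$, with equality only for the regular hexagon of inradius $1/2$. By compactness and~\eqref{eq:hex}, it suffices to treat small $s$. The cell is then bounded by the bisectors with six neighbors, at distances $1+t_i$ with $t_i\ge0$. Consecutive neighbors are at least $1$ apart, so each of the six angles between them is at least $\pi/3-C\sum t_i$. These angles add up to $2\pi$, and so $s\lesssim\sum t_i$.

The area is a smooth function of the six neighbors. Turning a side about its midpoint has no first-order effect, and each side of the regular hexagon has length $1/\sqrt3$. So the area is $a_0+\sum t_i/(2\sqrt3)+O(s^2)\ge a_0+cs$.
\end{proof}

\begin{lem}\label{lem:net}
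An optimal quantizer in $M_R$ with $N=AR^2/a_0$ sites is a net.
\end{lem}
\begin{proof}
Break ties between cells arbitrarily. Comparison with a cover of bounded radius shows that the optimal error is $O(N)$. By an area count, at least three quarters of the sites have another site within bounded distance. Among these, some site has a cell with bounded area and bounded error. Deleting it costs $O(1)$, since $D$ is comparable to $d^2$. Inserting a site at distance $\rho$ from $V$ gains at least $c\rho^4$. By optimality, the covering radius is bounded.

It follows that cells have bounded diameter. If two sites are at distance $\delta\le1$, deleting one of them costs $O(\delta)$. By an area count, some point is at distance at least $c$ from $V$, and inserting it gains at least $c'$. Hence $\delta$ is bounded below.
\end{proof}

\end{document}
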